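\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{theor}{Theorem}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Pm}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Uc}{\mathcal U}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Explosive fluctuations near stable equilibria]{Explosive fluctuations and breakdown of Lenard--Balescu theory near stable equilibria}
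\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lenard--Balescu theory predicts that a mean-field system of $N$ particles stays near a linearly stable homogeneous state until the collisional timescale $O(N)$, and that an earlier departure is exponentially unlikely in $N$. We show that this can fail for Newtonian dynamics with two species and a smooth interaction. For independent particles drawn from a smooth Penrose-stable state below a two-stream threshold, the velocity distribution changes by order one at time $T$ with probability $\exp(-N/T^3)$ for $T$ up to $N^{1/3}$, both up to logarithms. As a consequence, the kinetic limit fails for chaotic data with total relative entropy $O(\log^5N)$. The mechanism is a self-similar cascade of plasma echoes.
\end{abstract}

\section{Introduction}
\subsection{General overview}
Take two species of $N$ classical particles each on $\T=\R/2\pi\mathbb Z$, with masses $m_1,m_2$, evolving by Newton's equations,
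\begin{equation}\label{eq:Newton}
\dot x_{p,j}=v_{p,j},\qquad m_p\dot v_{p,j}=-\frac1N\sum_{p'=1}^2\sum_{l=1}^NV'(x_{p,j}-x_{p',l}),\qquad V(x)=\kappa\cos x,
\end{equation}
with coupling $\kappa>0$. This is the Hamiltonian mean-field model with two masses. Translating one species by $\pi$ gives the case of opposite charges. Let $\Pm$ be the initial law under which all particles are independent, with uniform positions and with velocity density $f_p$ for species $p$. These densities are steady for the Vlasov equation, and their linear stability is decided by the dispersion function
\[\e(\omega):=1-\kappa Z(\omega),\qquad Z(\omega):=\frac12\int_\R\frac{F'(v)}{v-\omega}\,dv,\qquad F:=\frac{f_1}{m_1}+\frac{f_2}{m_2},\]
extended by continuity from $\Im\omega>0$ to $\R$. The state is \emph{Penrose-stable} if $\e$ has no zero in $\Im\omega\ge0$~\cite{Penrose}. Kinetic theory~\cite{Balescu,Lenard} then predicts that the velocity distributions move only on the timescale $t=N\tau$, according to the Lenard--Balescu equation,
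\begin{equation}\label{eq:LB}
\partial_\tau f_p=\frac{\pi\kappa^2}{2m_p}\,\partial_v\sum_{p'}\frac1{|\e(v)|^2}\Big(\frac{f_{p'}\partial_vf_p}{m_p}-\frac{f_p\partial_vf_{p'}}{m_{p'}}\Big).
\end{equation}

No derivation of such an equation from Newton's laws is known. Duerinckx and Saint-Raymond~\cite{DSR} obtained the linearized collision operator near thermal equilibrium for $t\sim N^r$, $r<\frac1{18}$; see~\cite{D} for the nonlinear operator on shorter times and~\cite{DW} for well-posedness. The timescale $N$ has been reached for a truncated hierarchy with noise~\cite{DLB} and for a tagged particle in a free gas~\cite{BLB}. The obstacle identified in~\cite{DSR} is that filamented correlations might resonate with the long-time propagators, and a formal argument is given there that these resonances are harmless. In the same spirit, Feliachi and Bouchet~\cite{FB} formally derived a large deviation principle with speed $N$ around the Lenard--Balescu evolution, parallel to the one proved for hard spheres in~\cite{BGSS}. Rigorous results on lifetimes agree with this picture: certain stable states survive for polynomial times~\cite{CR}, while Penrose-unstable ones can be left in time $O(\log N)$~\cite{HN}.

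We prove that, for two species, resonances can destroy a Penrose-stable state long before collisions act, and we compute the probability of this event.

\subsection{Main result}
We make the following assumptions.
\begin{enumerate}[(H1)]
\item $f_1,f_2$ are positive Schwartz probability densities with $|f_p'|\le C\langle v\rangle f_p$.
\item The supremum of $\Re Z$ over $\{v\in\R:F'(v)=0\}$ is a positive number $1/\kappa_c$. It is attained at a single point $v_c$, and $F''(v_c)\ne0$.
\item $m_1\ne m_2$ and $f_1'(v_c)\ne0$.
\end{enumerate}
On the real line $\Im Z=\frac\pi2F'$, so $\e$ has no real zero for $\kappa<\kappa_c$. By the argument principle and continuity in $\kappa$, \emph{the state is Penrose-stable for all $\kappa<\kappa_c$}.

For example, (H1)--(H3) hold for any $m_1\ne m_2$ and two unit Maxwellians centered at $\pm u$, with $u$ large. Indeed, $F'=0$ then reads $v=u\tanh(uv+\frac12\log\frac{m_2}{m_1})$ and has three simple roots. At the two outer roots $\Re Z\to-\frac1{2m_p}$ as $u\uparrow\infty$, and at the middle one $\Re Z\sim\frac1{2u^2}(\frac1{m_1}+\frac1{m_2})$.

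\begin{theor}[Probability of an early macroscopic change]\label{th:main}
Assume \emph{(H1)--(H3)}. There is $\kappa_0<\kappa_c$ such that for every $\kappa\in(\kappa_0,\kappa_c)$ there are $c_0,C_0>0$ with the following property. For all $T\ge C_0$ and $N\ge C_0T^3\log^5T$, the event
\[E_T:=\Big\{\frac1N\sum_{j=1}^Nf_1(v_{1,j}(T))\le\int_\R f_1^2-c_0\Big\}\]
for the dynamics~\eqref{eq:Newton} satisfies
\[\exp\Big(-\frac{C_0N}{T^3}\Big)\,\le\,\Pm(E_T)\,\le\,\exp\Big(-\frac{N}{C_0T^3\log^4T}\Big).\]
\end{theor}

The observable in $E_T$ is initially close to $\int f_1^2$, and $c_0$ depends on neither $N$ nor $T$. So the exponential cost of a macroscopic change decreases from order $N$ to a power of $\log N$ as $T$ approaches $N^{1/3}$, a time at which~\eqref{eq:LB} predicts a change of order $N^{-2/3}$.

\begin{cor}[Failure of the kinetic limit]\label{cor:main}
In the same setting, there are times $T_N\simeq_\kappa N^{1/3}(\log N)^{-5/3}$ such that the following hold for large $N$.
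\begin{enumerate}[(i)]
\item $\Pm(E_{T_N})\ge e^{-C_\kappa\log^5N}$. Hence the empirical velocity distributions do not concentrate at speed $N$, uniformly on any kinetic time interval $[0,\tau_0]$, around any weakly continuous path starting from $(f_1,f_2)$.
\item There are initial laws $\Pm_N\le e^{C_\kappa\log^5N}\Pm$, translation invariant and exchangeable within each species, under which the velocity distribution $f_{N,1}^t$ of a particle of the first species satisfies
\[f_{N,1}^0\to f_1\quad\text{in $L^1$},\qquad\int f_1\,f_{N,1}^{T_N}\le\int f_1^2-c_0.\]
The marginals of $\Pm_N$ with $k$ particles of each species have relative entropy $O_\kappa(\frac kN\log^5N)$ with respect to the product state. Yet $\tau\mapsto f_{N,1}^{N\tau}$ does not converge, locally uniformly for $\tau\ge0$, to any weakly continuous path, and in particular not to a solution of~\eqref{eq:LB}.
\end{enumerate}
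\end{cor}

Thus the large deviation principle of~\cite{FB} does not extend to two species, and~\eqref{eq:LB} cannot be derived from Penrose stability and smallness of the initial relative entropy. The same holds on $\T^d$ for $V=\kappa\sum_i\cos x_i$, with Maxwellians in the other directions, since the coordinates decouple.

We do not settle the law of large numbers for exactly independent data. The formula $e^{-N/T^3}$ suggests that explosions become typical at $T\sim N^{1/3}$, but our estimates stop a logarithmic factor short of this time. We also do not follow the system after the explosion. The mechanism needs two masses and a state out of thermal equilibrium, so the tagged particle problem of~\cite{DSR} remains open.

Several ingredients come from physics. Nonlinear instability of linearly stable two-species plasmas was proposed by Dupree~\cite{Dupree} and observed in simulations~\cite{BTD,LD}. The special role of two mobile species near threshold was found in~\cite{CJ}. The cubic delay operator below and its explosive solutions appear in formal amplitude equations for weakly \emph{unstable} modes~\cite{Hickernell,BBP,BK}. We use this operator on the stable side, where the leading equation has no time derivative and shares the scaling of the local Vlasov dynamics. There is no conflict with Landau damping~\cite{FR,MV}. The triggering fluctuations have size $T^{-3/2}$ in $L^2$ and frequency $T$ in velocity, which is the critical $H^{3/2}$ scaling of~\cite{LZ}. For echo chains through many spatial modes, a different mechanism, see~\cite{Bed}.

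\medskip\noindent{\bf Outline of the paper.}
Section~\ref{sec:field} reduces the dynamics to one equation for the field and estimates its terms. Section~\ref{sec:formal} describes the mechanism formally. Section~\ref{sec:profile} constructs and linearizes a self-similar profile. Section~\ref{sec:proof} realizes it in the particle system and computes its probability.

\medskip\noindent{\bf Notation.}
\begin{enumerate}[$\bullet$]
\item We set $\alpha_p:=\kappa/m_p$, $\epsilon:=1-\kappa/\kappa_c$, and $G:=f_1/m_1^3+f_2/m_2^3$. Since $F'(v_c)=0$, (H3) gives $G'(v_c)\ne0$. We always take $\epsilon>0$ small.
\item Constants in $\lesssim,\simeq,O(\cdot)$ and $C$ depend only on the $f_p$, the $m_p$, and a number $\sigma$ that is fixed in Lemma~\ref{lem:match} in terms of them. Dependence on $\kappa$ is shown by a subscript.
\item $\langle y\rangle:=(1+y^2)^{1/2}$, $\hat f(\eta):=\int fe^{-iv\eta}dv$, and $D$ is the real-linear derivative with respect to the field.
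\end{enumerate}

\section{Field formalism and a priori estimates}\label{sec:field}
Time runs over $[-T,-t_1]$, with $T$ large and $1\le t_1\le T/2$. A \emph{field} is a bounded complex function on this interval, extended by $0$ for $t<-T$. For a function $u$ on $(-\infty,-t_1]$ we write $u_T:=u\one_{t\ge-T}$.

\subsection{The field equation}
Given a field $\rho$ and a \emph{label} $(x_0,v)\in\T\times\R$, define $x(t)=vt+\xi(t)$ by
\begin{equation}\label{eq:traj}
\ddot x=\Im(\rho e^{ix}),\qquad\xi(-T)=x_0,\quad\dot\xi(-T)=0.
\end{equation}
The map $(x_0,v)\mapsto(x,\dot x)(t)$ is symplectic. For a measure $\nu$ on labels, and a field $\psi$, set
\[\Rc_\nu[\rho](t):=\int e^{-ix(t)}d\nu,\qquad A_\psi(v,t):=\int_{-\infty}^t\psi(s)e^{ivs}ds.\]
A function $f(v)$ is identified with the measure $f\,dv\,dx_0/2\pi$.

\begin{lem}[Response formula]\label{lem:Kubo}
For Schwartz $f$, let $K_f(s):=\frac i2\widehat{f'}(s)\one_{s>0}$ and $\Nc_f[\rho]:=\Rc_f[\rho]-K_f*\rho$. Then $\Nc_f[0]=0$ and
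\[D\Nc_f[\rho]\psi(t)=\int_\R f'(v)e^{-ivt}\,\Psi[\rho,\psi](v,t)\,dv,\]
where, with $B:=e^{i\xi}\partial_{x_0}\xi$,
\[\Psi[\rho,\psi](v,t):=\fint_\T e^{-i\xi(t)}\int_{-T}^t\Im(A_\psi\dot B)(s)\,ds\,dx_0.\]
\end{lem}

\begin{proof}
The Hamiltonian is $\frac12\dot x^2+\Re(\rho e^{ix})$. So the variation of $g=e^{-ix(t)}$ is $\int_{-T}^t\{g,h_s\}ds$, with $h_s=\Re(\psi(s)e^{ix(s)})$ and the Poisson bracket taken in $(x_0,v)$. Since $\int f\{g,h_s\}=\int f'g\,\partial_{x_0}h_s$, we get
\[D\Rc_f[\rho]\psi(t)=-\int f'e^{-ivt}\fint e^{-i\xi(t)}\int_{-T}^t\Im(\dot A_\psi B)\,ds\,dx_0\,dv.\]
Integrate by parts in $s$. As $\fint\partial_{x_0}\xi=1$ and $\fint e^{-2i\xi}\partial_{x_0}\xi=0$, the boundary term equals $\frac i2\int f'e^{-ivt}A_\psi(v,t)dv=K_f*\psi(t)$.
\end{proof}

Let $\mu_p$ be the empirical measure of $N$ labels of species $p$, and $\nu_p:=\mu_p-f_p$. Move species $p$ in the field $\alpha_p\rho$. The particles obey~\eqref{eq:Newton} on any time interval where $\rho=\sum_p\Rc_{\mu_p}[\alpha_p\rho]$, that is, where
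\begin{equation}\label{eq:field}
\Ec\rho=\Nc[\rho]+\Sc[\rho],
\end{equation}
with
\[\Ec\rho:=\rho-\kappa K_F*\rho,\qquad\Nc[\rho]:=\sum_p\Nc_{f_p}[\alpha_p\rho],\qquad\Sc[\rho]:=\sum_p\Rc_{\nu_p}[\alpha_p\rho].\]
The symbol of $\Ec$ is $1-\kappa\int K_F(s)e^{i\omega s}ds=\e(\omega)$.

\subsection{Norms and linear estimates}
A positive weight $W$ is \emph{admissible} if $W(s)\le(s/t)^{1/8}W(t)$ for $s\le t<0$. Define
\[\Omega_0:=\langle vt\rangle^{-1},\qquad\Omega:=\langle vt\rangle^{-\frac12}+\frac{(|t|/T)^{1/4}}{\log T},\qquad\Lambda:=1+|vt|^{-\frac14},\]
so that $\Omega_0\le\Omega\le2$, and
\[\|\psi\|_W:=\sup_{v,t}\frac{|t||A_\psi(v,t)|}{W(t)\Omega(v,t)},\qquad[u]_W:=\sup_{t\le-t_1}\frac{t^2(|u|+|t||\dot u|)}{W(t)}.\]
The first term of $\Omega$ accounts for the coherent wave, the second for the thermal background. All weights below are admissible. Then $W\Omega/|t|$ is nondecreasing in $t$. Hence multiplication by $\one_{t\ge t'}$ has norm at most $2$, and convolution with a kernel $k$ on $\R^+$ has norm at most $\|k\|_{L^1}$, because $A_{k*\psi}(v,t)=\int k(s)e^{ivs}A_\psi(v,t-s)ds$.

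\begin{lem}\label{lem:lin}
We have $\|\Ec\psi\|_W\lesssim\|\psi\|_W$ and $\|\Ec^{-1}\psi\|_W\lesssim\epsilon^{-1}\|\psi\|_W$, and $\Ec^{-1}$ is causal. If $[u]_W\le1$, then
\[|t||A_{u_T}|\lesssim W\Omega_0,\qquad\|(\Ec-\e(0))u_T\|_{W|t|^{-1/2}}\lesssim1.\]
\end{lem}

\begin{proof}
By (H2) and $\Im Z'(v_c)\ne0$, we have $|\e(\omega)|\gtrsim\min\{1,\epsilon+|\omega-v_c|\}$ on $\R$. Also $|Z|+|Z'|\lesssim\langle\omega\rangle^{-2}$. Write $\Ec^{-1}=1+k*$. The symbol $h=1/\e-1$ of $k$ is analytic in the upper half-plane, so $k$ lives on $\R^+$. Moreover
\[\|k\|_{L^1}\lesssim\|h\|_{L^2}^{1/2}\|h'\|_{L^2}^{1/2}\lesssim(\epsilon^{-1/2}\epsilon^{-3/2})^{1/2}=\epsilon^{-1}.\]

The bound on $A:=A_{u_T}$ follows by integrating by parts. For $s>0$, interpolating it with $|A(v,t-s)-A(v,t)|\lesssim sW/t^2$ and using $|e^{ivs}-1|\lesssim|vs|^{1/2}$ gives
\[|e^{ivs}A(v,t-s)-A(v,t)|\lesssim s^{\frac12}W(t)|t|^{-\frac32}\langle vt\rangle^{-\frac12}.\]
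It remains to integrate against $\kappa|K_F(s)|$.
\end{proof}

\subsection{Nonlinear estimates}
We first control trajectories in terms of $A_\rho$ alone.

\begin{lem}\label{lem:traj}
Let $\Omega_1\in\{\Omega,\Omega_0,1\}$ and $L(t):=\int_{-T}^t\Omega_1\frac{ds}{|s|}$. Set $P:=|t|A_\rho$ and $w:=|t|\dot\xi$. If $|P|\le\delta\Omega_1$ with $\delta$ small enough, then
\[|w|\le2\delta\Omega_1,\qquad w=\Im(Pe^{i\xi})+O(\delta^2).\]
Suppose that $P$ depends on parameters, and let $\partial$ be a derivative of order $1\le j\le5$ in $x_0$ and these parameters. If the derivatives of $P$ involved in $\partial$ are $O(\Omega_1)$, then
\[|\partial\xi|\lesssim e^{jL/100},\qquad|\partial w|\lesssim\Omega_1e^{jL/100}.\]
\end{lem}

\begin{proof}
Integrating $\ddot\xi=\Im(\dot A_\rho e^{i\xi})$ by parts gives
\begin{equation}\label{eq:w}
w=\Im(Pe^{i\xi})-J\big[\Re(Pe^{i\xi})w\big],\qquad Jh(t):=|t|\int_{-T}^th\,\frac{ds}{s^2},
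\end{equation}
and $\xi=x_0+\int_{-T}^tw\frac{ds}{|s|}$. Since $\Omega_1(v,s)\le(s/t)^{1/4}\Omega_1(v,t)$ for $s\le t$, we have $J(\Omega_1\phi)\le\frac43\Omega_1\phi$ for nondecreasing $\phi\ge0$. The first two claims follow.

For derivatives we argue by induction on $j$. Apply $\partial$ to~\eqref{eq:w}. Each term without $\partial\xi$ or $\partial w$ contains $P$ or one of its derivatives, so it is $O(\Omega_1e^{jL/100})$. With $M(t):=\sup_{s\le t}|\partial\xi(s)|$, we get
\[|\partial w|\le C\Omega_1\big(\delta M+e^{jL/100}\big)+2\delta J|\partial w|.\]
The last term can be absorbed. Then $M\le1+C\int(\delta M+e^{jL/100})\,dL$, and Gr\"onwall's lemma concludes if $C\delta\le\frac1{200}$.
\end{proof}

Let $\Psi_2[\rho,\psi]$ be the quadratic term in the Taylor expansion of $\Psi$ in $\rho$ at $0$. For a function $\Phi(v,t)$, write $|\Phi|_*:=|t|(|\Phi|+|t||\partial_t\Phi|)$.

\begin{lem}\label{lem:Psi}
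Let $\Omega_1,\Omega_2\in\{\Omega,\Omega_0\}$, $|t||A_\rho|\le\delta\Omega_1$ with $\delta$ small, and $|t||A_\psi|\le W\Omega_2$. Then
\[|\Psi|_*+|\Psi_2|_*\lesssim\delta^2W\Omega_1\Omega_2\Lambda,\qquad|\Psi-\Psi_2|_*\lesssim\delta^4W\Omega_1\Omega_2\Lambda.\]
\end{lem}

\begin{proof}
Consider the fields $\theta\rho/\delta$ with $|\theta|\le\delta$. Here $L\le C+\log_+\frac1{|vt|}$, so $e^{L/20}\lesssim\Lambda$. Since $|t|\dot B=\partial_{x_0}(we^{i\xi})$, Lemma~\ref{lem:traj} gives for $k\le4$,
\begin{equation}\label{eq:Psi}
|\partial_\theta^k\Psi|\lesssim\Lambda\int_{-T}^t|A_\psi|\,\Omega_1\frac{ds}{|s|}\lesssim\frac{W\Omega_1\Omega_2\Lambda}{|t|}.
\end{equation}
The last bound also holds for $|t|\partial_t\partial_\theta^k\Psi$, as $\partial_t$ falls either on $e^{-i\xi(t)}$ or on the upper limit. Now $\Psi$ vanishes at $\theta=0$. It is even in $\theta$, by the change of variable $x_0\mapsto x_0+\pi$. Taylor's formula concludes.
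\end{proof}

\begin{lem}\label{lem:sum}
Let $u(t)=\int e^{-ivt}\Phi(v,t)\,dv$ for $t\ge-T$.
\begin{enumerate}[(i)]
\item If $|\Phi|_*\le W\langle vt\rangle^{-q}\Lambda$ with $0<q'<q\le1$, then $|t||A_u(\omega,t)|\lesssim_{q,q'}W\langle\omega t\rangle^{-q'}$.
\item If $|\Phi|_*\le W\Omega^2\Lambda|f_p'|$, then $\|u\|_W\lesssim1$.
\end{enumerate}
In particular, $\|D\Nc[\rho]\psi\|_W\lesssim\|\rho\|_1^2\|\psi\|_W$ when $\|\rho\|_1$ is small, where $\|\cdot\|_1$ is the norm with $W=1$.
\end{lem}

\begin{proof}
Split $[-T,t]$ into blocks contained in $[-2\ell,-\ell]$, with $\ell=2^j|t|$. If $|\Phi|_*\le Wm$, an integration by parts in time bounds the contribution of a block to $A_u(\omega,t)$ by
\[\frac{CW(-\ell)}\ell\int_\R\min\{\ell,|v-\omega|^{-1}\}\,m(v,-\ell)\,dv.\]
In case~(i) the integral is $O(\langle\omega\ell\rangle^{-q'})$. In case~(ii), use $\Omega^2\le2\Omega_0+2(\ell/T)^{1/2}\log^{-2}T$. The first term falls under~(i). The second contributes $O((\ell/T)^{1/2}/\log T)$, because $\int\min\{\ell,|v-\omega|^{-1}\}\Lambda|f_p'|\,dv\lesssim\log T$. By admissibility, the sums over $j$ are dominated by $j=0$.
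\end{proof}

\subsection{Discreteness}
Given $0<b\le1$, set $\Delta:=b\,T^{-2}\log^{-2}T$. We call the labels \emph{$b$-regular} if, for $p=1,2$,
\begin{itemize}
\item $|\nu_p(Q)|\le\Delta$ for all rectangles $Q\subset\T\times[-T^2,T^2]$ of height at most $1/T$;
\item $|\nu_p|(\{|v|>T^2\})\le\Delta$.
\end{itemize}
This condition does not involve the field. It nevertheless controls $\Sc[\rho]$ for all small fields at once.

\begin{lem}\label{lem:noise}
For $T$ large depending on $b$, independent labels with laws $f_p$ are $b$-regular with probability at least
\[1-T^C\exp\Big(-\frac{b^2N}{CT^3\log^4T}\Big).\]
If they are $b$-regular and $\|\rho\|_1$ is small, then
\[\|\Sc[\rho]\|_{(|t|/T)^{1/8}}\lesssim b,\qquad\|D\Sc[\rho]\psi\|_W\lesssim b\|\psi\|_W,\qquad\Big|\int f_1(\dot x(t))\,d\nu_1\Big|\le T^{-\frac12},\]
where $x$ is the trajectory in the field $\alpha_1\rho$.
\end{lem}

\begin{proof}
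Each rectangle lies between two rectangles of a grid of mesh $T^{-3}$, whose $f_p$-masses differ by $O(T^{-3})\ll\Delta$. There are $T^C$ relevant grid rectangles, each of mass $O(1/T)$. By Bernstein's inequality, each has discrepancy above $\Delta/2$ with probability at most $2e^{-NT\Delta^2/C}$. The tail $\{|v|>T^2\}$ has mass $\ll\Delta$ and is treated in the same way.

Now fix regular labels. On a strip of height $\simeq1/T$, integrating by parts in both variables gives
\begin{equation}\label{eq:strip}
\Big|\int_{\rm strip}H\,d\nu_p\Big|\lesssim\Delta\max_{i,j\le1}\,\sup_{\rm strip}|\partial_{x_0}^i(T^{-1}\partial_v)^jH|.
\end{equation}
We apply Lemma~\ref{lem:traj} with $\Omega_1=1$, so that $e^L=T/|t|$, and with $Tv$ as a parameter. This is allowed because $\partial_vA_\rho=i(tA_\rho-\int_{-T}^tA_\rho)$ implies
\[T^{-1}|\partial_vP|\le\tfrac{|t|}T\big(1+\log\tfrac T{|t|}\big)\sup|P|\lesssim\sup|P|.\]
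We have $A_{\Sc[\rho]}(\omega,t)=\sum_p\int H_p\,d\nu_p$ with $H_p=\int_{-T}^te^{i(\omega-v)s}e^{-i\xi(s)}ds$. Integrating by parts in $s$, the derivatives of $H_p$ in~\eqref{eq:strip} are bounded by $C\min\{T,|v-\omega|^{-1}\}(T/|t|)^{1/20}$. Summing over the $O(T^3)$ strips and adding the tail, we get
\[|t||A_{\Sc[\rho]}|\lesssim\Delta T^2\log T\,(|t|/T)^{\frac{19}{20}}=\frac b{\log T}(|t|/T)^{\frac{19}{20}}.\]
This proves the first bound. For the second, fix $t$ and also differentiate in the direction $\psi$. This costs the factor
\[\sup_{v,\,s\le t}|s||A_\psi(v,s)|\le2\|\psi\|_WW(t)(T/|t|)^{\frac18},\]
which is affordable as $\frac{19}{20}-\frac18>\frac14$. For the third bound, apply~\eqref{eq:strip} to $H=f_1(v+w/|t|)$. Its derivatives are $O(T^{1/20}\langle v\rangle^{-2})$, so the total is $O(\Delta T^{21/20})$.
\end{proof}

\section{Formal argument and main difficulties}\label{sec:formal}
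For $1<q_1<q_2$, let $q_3:=q_1+q_2-1$. Define the cubic echo operator
\begin{equation}\label{eq:C}
\Cc[\rho](t):=-\frac{\pi i}4\,t^4\iint_{1<q_1<q_2}(q_1-1)^2\rho(q_1t)\rho(q_2t)\overline{\rho(q_3t)}\,dq_1dq_2.
\end{equation}
For $\sigma\in\R$ and $e(t):=|t|^{-2+i\sigma}$, we have $\Cc[e]=-\frac{\pi i}4I(\sigma)e$, where
\[I(\sigma):=\iint_{1<q_1<q_2}\frac{(q_1-1)^2}{(q_1q_2q_3)^2}\Big(\frac{q_1q_2}{q_3}\Big)^{i\sigma}dq_1dq_2.\]
These definitions are used below. The rest of this section is heuristic.

\subsection{A scale-invariant amplitude equation}
Suppose that the field varies slowly in the frame moving at velocity $v_0$. Only particles with $v\approx v_0$ resonate, so we may freeze the slopes $f_p'$ there. Without $\Sc$, equation~\eqref{eq:field} becomes
\[\e(v_0)\rho=\kappa^3G'(v_0)\,\Cc[\rho]+O(\rho^5).\]
All terms are covariant under $\rho\mapsto\ell^2\rho(\ell\,\cdot)$. Near threshold, the Landau responses of the two species almost cancel in $\e(v_0)$. Their echoes carry different powers of the masses and do not cancel. So $\rho=ae$ is a solution with $a^2\simeq\epsilon$, and it remains weakly nonlinear at every scale. It grows from size $T^{-2}$ to a size independent of $T$ in time $T$. For a single mass, $G'$ is proportional to $F'$ and this small parameter disappears.

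At time $-T$ the wave perturbs $f_p$ by $O(1/T)$ in a velocity layer of width $1/T$. The relative entropy of such a perturbation is $N/T^3$, which explains Theorem~\ref{th:main}.

\subsection{Main difficulties}
\begin{enumerate}[$\bullet$]
\item For $T$ near $N^{1/3}$, the wave is initially much weaker than the thermal field $N^{-1/2}$. It dominates only in its own layer. This is why the norm $\|\cdot\|_W$ resolves velocities.
\item The cascade crosses $\log T$ dyadic scales, so even the quintic terms accumulate. We need a profile that is exact to all orders in the amplitude.
\item We do not know that the profile is stable. We show that it has finitely many nondecaying modes and tune them to each realization of the noise. This costs only a power of $T$ in probability.
\end{enumerate}

\section{The self-similar profile}\label{sec:profile}
\subsection{Response of a constant slope}
Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$, and $f^n(v):=v\chi(v/n)$. Then $(f^n)'\to1$ boundedly, and $\widehat{(f^n)'}/2\pi$ is an approximate identity.

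\begin{lem}\label{lem:cubic}
For fields $\rho,\psi$ with $|t||A_\rho|\lesssim\Omega_0$, we have $\int e^{-ivt}\Psi_2[\rho,\psi]\,dv=D\Cc[\rho]\psi$.
\end{lem}

\begin{proof}
Let $g(t,x,v)$ be the transport of a Schwartz function $f(v)$ by~\eqref{eq:traj}, and set $\hat g_k(t,\eta):=\int\!\fint e^{-ikx-iv(\eta-kt)}g\,dx\,dv$. Then $\Rc_f[\rho](t)=\hat g_1(t,t)$. With $\rho^+=\rho$ and $\rho^-=\bar\rho$,
\[\partial_t\hat g_k(t,\eta)=-\tfrac12(\eta-kt)\sum_\pm\pm\rho^\pm(t)\,\hat g_{k\mp1}(t,\eta\mp t).\]
Iterating three times, the cubic part of $\Rc_f[\rho](t)$ is
\[-\frac i8\sum_\varsigma\int_{s_1<s_2<s_3<t}(t-s_3)\big(t-\varsigma_3s_3-(1-\varsigma_3)s_2\big)\,\widehat{f'}\Big(t-\sum_j\varsigma_js_j\Big)\prod_j\rho^{\varsigma_j}(s_j)\,ds,\]
where $\varsigma\in\{\pm1\}^3$ has sum $1$. Take $f=f^n$ and $n\uparrow\infty$. The integral over a level set of $\sum\varsigma_js_j$ is continuous in the level. For $\varsigma=(+,-,+)$ and $(+,+,-)$ we have $\sum\varsigma_js_j<t$, so these terms tend to $0$. The term $(-,+,+)$ tends to~\eqref{eq:C}, with $s_3=q_1t$ and $s_2=q_2t$.

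By polarization, the derivative of the cubic part in the direction $\psi$ converges to $D\Cc[\rho]\psi$. By Lemma~\ref{lem:Kubo}, this derivative is $\int(f^n)'e^{-ivt}\Psi_2\,dv$. Dominated convergence applies to it, by the first bound in~\eqref{eq:Psi} and $A_\psi(\cdot,s)\in L^2(\R)$.
\end{proof}

We shall freeze slopes by means of
\begin{equation}\label{eq:freeze}
|f_p'(v)-f_p'(0)|\lesssim|v|^{\frac14}\le|t|^{-\frac14}\langle vt\rangle^{\frac14}.
\end{equation}

\begin{lem}[Exact profile]\label{lem:exact}
There is a continuous function $\Gamma(a)=-\frac{\pi i}4I(\sigma)a^2+O(a^4)$ of small $a>0$, independent of $f_p$, such that
\[\big\|\Nc_{f_p}[ae_T]-f_p'(0)\Gamma(a)\,ae_T\big\|_{(|t|/T)^{1/8}+|t|^{-1/4}}\lesssim a^3.\]
\end{lem}

\begin{proof}
We have $|t||A_{e_T}|\lesssim\Omega_0$, and $\Omega_0^2\Lambda$ is integrable in $v$. By Lemmas~\ref{lem:Kubo} and~\ref{lem:Psi}, we may therefore define, for all $-T\le t<0$,
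\[\Nc^T(t):=\lim_n\Nc_{f^n}[ae_T](t)=\int_0^1\!\!\int_\R e^{-ivt}\Psi[\theta ae_T,ae_T]\,dv\,d\theta.\]
By~\eqref{eq:freeze} and Lemma~\ref{lem:sum}(i), $\|\Nc_{f_p}[ae_T]-f_p'(0)\Nc^T\|_{|t|^{-1/4}}\lesssim a^3$.

For $T'>T$, the field $\psi=a(e_{T'}-e_T)$ satisfies $|t||A_\psi|\lesssim a(|t|/T)^{1/8}\Omega_0$ for $t\ge-T'$. Trajectories in the field $ae_T$ are the same whether they start at $-T$ or at $-T'$. Integrating the derivative along the segment from $ae_T$ to $ae_{T'}$ gives
\[\Nc^{T'}-\Nc^T=\int e^{-ivt}\Phi\,dv,\qquad|\Phi|_*\lesssim a^3(|t|/T)^{\frac18}\Omega_0^2\Lambda.\]
So $\Nc^T$ converges to some $\Nc^\infty$, locally uniformly in $t<0$ and uniformly in $a$. By Lemma~\ref{lem:sum}(i), $\|(\Nc^\infty)_T-\Nc^T\|_{(|t|/T)^{1/8}}\lesssim a^3$.

If $x(t)$ solves~\eqref{eq:traj} in the field $\rho$, then $x(\ell t)$ solves it in the field $\ell^2\rho(\ell t)$. Hence the constant-slope response commutes with $\rho\mapsto\ell^2\rho(\ell\,\cdot)$. By translation in $x$, it also commutes with constant phase factors. As $\ell^2e(\ell t)=\ell^{i\sigma}e(t)$, we get $\ell^2\Nc^\infty(\ell t)=\ell^{i\sigma}\Nc^\infty(t)$. Thus $\Nc^\infty=\Gamma(a)ae$ with $\Gamma$ continuous. Finally, Lemmas~\ref{lem:Psi} and~\ref{lem:cubic} give $\Nc^T=\Cc[ae_T]+O(a^5t^{-2})$, which yields the expansion of $\Gamma$.
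\end{proof}

\subsection{Matching with the dispersion function}
\begin{lem}\label{lem:match}
There is $\sigma\in\R$ with $I(\sigma)\ne0$ such that, for all small $\epsilon>0$, one can find $v_0=v_c+O(\epsilon)$ and $a>0$ with $a^2\simeq\epsilon$ satisfying
\begin{equation}\label{eq:match}
\e(v_0)=\sum_p\alpha_pf_p'(v_0)\,\Gamma(\alpha_pa).
\end{equation}
\end{lem}

\begin{proof}
We first show that $I$ meets every open half-plane $\{\Re(cz)>0\}$, $c\in\C\setminus\{0\}$. Write $I(\sigma)=\int e^{i\sigma U}d\mathfrak m$, where $\mathfrak m$ is a finite positive measure and
\[U=\log\Big(1+\frac{(q_1-1)(q_2-1)}{q_3}\Big)>0.\]
Then $\int U^{-3/2}d\mathfrak m<\infty$, since $(q_1-1)^{1/2}(q_2-1)^{-3/2}$ is integrable on $1<q_1<q_2<2$. Hence, as $h\downarrow0$,
\[\int_\R I(\sigma)e^{-h|\sigma|}d\sigma=\int\frac{2h}{h^2+U^2}\,d\mathfrak m\lesssim h^{\frac12}\to0.\]
If $\Re(cI)\le0$ everywhere, monotone convergence forces $\Re(cI)\equiv0$. This is impossible, because $2\Re(cI)$ is the Fourier transform of the sum of two nonzero measures carried by $(0,\infty)$ and $(-\infty,0)$.

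Set $\gamma:=-\frac{\pi i}4\kappa_c^3G'(v_c)I(\sigma)$ and $z:=\kappa_cZ'(v_c)\notin\R$. By the above, we can choose $\sigma$ so that $\Im(\gamma\bar z)$ has the same sign as $\Im\bar z$. Then $1=zy_1+\gamma y_2$ has a unique real solution, and $y_2>0$. With $v_0=v_c+\epsilon y_1$ and $a^2=\epsilon y_2$, equation~\eqref{eq:match} divided by $\epsilon$ reads $1=zy_1+\gamma y_2+o(1)$. The remainder is continuous and uniformly small on compact subsets of $\R\times(0,\infty)$. Brouwer's theorem gives a solution.
\end{proof}

From now on we work in the Galilean frame in which $v_0=0$. All previous estimates are uniform under this bounded shift. We set $\rho_*:=ae_T$ and $\e_0:=\e(0)$, so that
\begin{equation}\label{eq:e0}
\e_0=-\tfrac{\pi i}4I(\sigma)\kappa^3G'(0)\,a^2+O(a^4),\qquad|\e_0|\simeq a^2\simeq\epsilon.
\end{equation}

\subsection{The linearized operator}
Define $\Mc$ and $\Mc_T$ by
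\[D\Cc[e]\psi=-\tfrac{\pi i}4I(\sigma)\Mc\psi,\qquad D\Cc[e_T]\psi_T=-\tfrac{\pi i}4I(\sigma)\Mc_T\psi.\]
Thus $\Mc_T$ is obtained from $\Mc$ by restricting the integral to $q_3\le T/|t|$. Neither operator depends on $\kappa$.

\begin{lem}\label{lem:M}
If $\psi$ is integrable on $(-\infty,-t_1]$ and $|t||A_\psi(0,t)|\le W$, then $[\Mc\psi]_W\lesssim1$ and
\[|(\Mc-\Mc_T)\psi(t)|\lesssim\frac{|t|}T\,\frac{W(t)}{t^2}\qquad\text{for }t\ge-T.\]
Moreover, for any field $\psi$, we have $|t||A_{\Mc_T\psi}|\lesssim\|\psi\|_WW\langle vt\rangle^{-3/4}$.
\end{lem}

\begin{proof}
By~\eqref{eq:C},
\[I(\sigma)\Mc\psi(t)=\int_1^\infty\Big((k_1+k_2)(q)\,\psi(qt)+|t|^{2i\sigma}k_3(q)\,\overline{\psi(qt)}\Big)dq,\]
where
\begin{align*}
k_1(q)&=(q-1)^2\int_q^\infty y^{-2+i\sigma}(q+y-1)^{-2-i\sigma}dy,\\
k_2(q)&=\int_1^q(y-1)^2y^{-2+i\sigma}(q+y-1)^{-2-i\sigma}dy,\\
k_3(q)&=\int_1^{(q+1)/2}(y-1)^2y^{-2+i\sigma}(q+1-y)^{-2+i\sigma}dy.
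\end{align*}
These kernels satisfy $k_j(1)=k_j'(1)=0$ and $|k_j^{(n)}(q)|\lesssim q^{-1-n}$ for $n\le2$. Write $\psi(qt)=t^{-1}\partial_qA_\psi(0,qt)$, and note that $|A_\psi(0,qt)|\le W(t)/|t|$. One integration by parts bounds $\Mc\psi$, and a second one bounds $t\partial_t\Mc\psi$.

The kernels of $\Mc-\Mc_T$ carry the extra constraint $q_3>S:=T/|t|$. They vanish at $q=1$. The first two are Lipschitz with derivative $O((S+q)^{-2})$, and the third is $k_3\one_{q>S}$. Their total variation is thus $O(1/S)$, which gives the second bound. The last claim follows from Lemmas~\ref{lem:cubic}, \ref{lem:Psi} and~\ref{lem:sum}(i), with $\Omega_1=\Omega_0$ and $\Omega_2=\Omega\le2$.
\end{proof}

\begin{lem}[Finitely many modes]\label{lem:modes}
There are $\zeta\in(0,\frac1{16}]$, $z_0\ge1$, and a finite-dimensional real space $\Uc$ of complex exponential polynomials on $\R$, all depending only on $\sigma$, with the following property. Set
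\[W_0:=(|t|/T)^\zeta+(t_1/|t|)^\zeta,\qquad W_+:=(T/|t|)^{z_0}.\]
Let $W\in\{W_0,W_+\}$, and let $g$ vanish for $t<-T_0$, where $T_0\le T$. Then $u-\Mc u=g$ has a solution on $(-\infty,-t_1]$, real-linear in $g$, with $[u]_W\lesssim[g]_W$. For $t<-T_0$, this solution vanishes if $W=W_+$, and it equals $e(t)h(\log\frac T{|t|})$ with $h\in\Uc$ if $W=W_0$.
\end{lem}

\begin{proof}
Use the variable $r=\log(T/|t|)$, write $u=eh$ and $g=e\phi$, and extend $\phi$ by zero for $t>-t_1$. Identifying $\C$ with $\R^2$, the equation becomes $h-\mathsf k*h=\phi$. Here $\mathsf k$ is a matrix kernel on $\R^+$ with $\mathsf k(0)=0$, whose derivatives up to order $2$ are $O(e^{-2r})$. Its Laplace transform $\tilde{\mathsf k}$ is analytic and $O(\langle z\rangle^{-2})$ for $\Re z\ge-1$. So $\det(1-\tilde{\mathsf k})$ has finitely many zeros there.

Choose $\zeta$ so that no zero lies on $\Re z=\pm\zeta$, and $z_0$ to the right of all zeros. For $\mu\in\{-\zeta,\zeta,z_0\}$, set
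\[\mathsf g_\mu(r):=\frac1{2\pi i}\int_{\Re z=\mu}\big((1-\tilde{\mathsf k}(z))^{-1}-1\big)e^{zr}dz.\]
Moving the line slightly in both directions shows that $e^{-\mu r}\mathsf g_\mu\in L^1(\R)$. Hence $1+\mathsf g_\mu*$ inverts $1-\mathsf k*$ on functions that are $O(e^{\mu r})$. Moving the line to $+\infty$ shows that, for $r<0$, $\mathsf g_{z_0}$ vanishes and $\mathsf g_{\pm\zeta}$ are finite sums of residues. Let $\Uc$ be the span of the translates of the columns of these sums.

For $W_+$, take $h=\phi+\mathsf g_{z_0}*\phi$. For $W_0=e^{-\zeta r}+(t_1/T)^\zeta e^{\zeta r}$, split $\phi=\phi_-+\phi_+$ according to which term of $W_0$ is larger, and take
\[h=\phi+\mathsf g_{-\zeta}*\phi_-+\mathsf g_\zeta*\phi_+.\]
In both cases $|h|\lesssim W[g]_W$, and $h$ has the stated form for $t<-T_0$. The bound on $\dot u$ follows from $u=g+\Mc u$ and Lemma~\ref{lem:M}.
\end{proof}

\section{Explosion in the particle system}\label{sec:proof}
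Let $T_0:=T/R$. We choose parameters in the following order:
\begin{itemize}
\item $\beta>0$ small, independently of $\kappa$;
\item $\epsilon$ small, which determines $\kappa_0$;
\item $R,t_1$ large and $b$ small, depending on $\kappa$;
\item $T$ large, depending on all of these.
\end{itemize}
The particles will obey~\eqref{eq:Newton} on $[-T_0,-t_1]$. The earlier interval $[-T,-T_0)$ is only a device to describe a fluctuation of the initial data. During it, the particles move independently in a prescribed field $\rho_*+\lambda$, with $\lambda$ in the space
\[\Uc_T:=\big\{e(t)h(\log\tfrac T{|t|})\one_{-T\le t<-T_0}:h\in\Uc\big\},\qquad|\lambda|:=\sup_{[0,\log R]}|h|.\]
As a normed space, $\Uc_T$ does not depend on $T$. Integration by parts and the finite dimension of $\Uc$ give
\begin{equation}\label{eq:lambda}
|A_\lambda(v,t)|\lesssim_\kappa|\lambda|\,T^{-1}\langle vT\rangle^{-1}.
\end{equation}
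Finally, set $\Bc:=\{\rho:\|\rho-\rho_*\|_{W_0}\le\beta a\}$. Since $W_0\le2$ on $[-T,-t_1]$, we have $\|\rho\|_1\lesssim a$ on $\Bc$.

\subsection{Construction of the solution}
\begin{prop}\label{prop:solve}
If the labels are $b$-regular, there is $\lambda_0\in\Uc_T$ with $|\lambda_0|\le1$ such that the following holds. For every $\lambda\in\Uc_T$ with $|\lambda-\lambda_0|\le T^{-z_0-2}$, there is a field $\rho\in\Bc$ that equals $\rho_*+\lambda$ for $t<-T_0$ and solves~\eqref{eq:field} on $[-T_0,-t_1]$.
\end{prop}

\begin{proof}
We look for zeros of $\Fc(\rho):=\one_{t\ge-T_0}(\Ec\rho-\Nc[\rho]-\Sc[\rho])$. In Steps~1 and~2, $W$ is $W_0$ or $W_+$.

\step1 Linearization. We claim that for $\rho\in\Bc$,
\begin{equation}\label{eq:linN}
\|D\Nc[\rho]\psi+D\Sc[\rho]\psi-\e_0\Mc_T\psi\|_W\lesssim\big(a^4+\beta a^2+a^2t_1^{-\frac14}+b\big)\|\psi\|_W.
\end{equation}
The term $D\Sc$ contributes $b$, by Lemma~\ref{lem:noise}. In
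\[D\Nc[\rho]\psi=\sum_p\alpha_p\int f_p'e^{-ivt}\Psi[\alpha_p\rho,\psi]\,dv,\]
we make three replacements, each estimated by Lemmas~\ref{lem:Psi} and~\ref{lem:sum}.
\begin{itemize}
\item Replacing $\Psi$ by $\Psi_2$ costs $a^4$.
\item Replacing $\rho$ by $\rho_*$ costs $\beta a^2$, by polarization of the quadratic form $\Psi_2$.
\item Replacing $f_p'(v)$ by $f_p'(0)$ costs $a^2t_1^{-1/4}$. Here we use~\eqref{eq:freeze}, $\Omega_1=\Omega_0$, and Lemma~\ref{lem:sum}(i) with $q=\frac34$ and $q'=\frac12$.
\end{itemize}
By Lemma~\ref{lem:cubic} and~\eqref{eq:e0}, what remains is $(\e_0+O(a^4))\Mc_T\psi$. Since $\Mc_T$ is bounded by Lemma~\ref{lem:M}, the claim follows.

\step2 Approximate inverse. For a field $g$ supported in $t\ge-T_0$, let $\psi_1:=\Ec^{-1}g$. Let $u$ solve $u-\Mc u=\Mc\psi_1$ as in Lemma~\ref{lem:modes}, and set $\Pc_Wg:=\psi_1+u_T$. By Lemmas~\ref{lem:lin}, \ref{lem:M} and~\ref{lem:modes},
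\begin{equation}\label{eq:P}
\|\Pc_Wg\|_W+[u]_W\lesssim a^{-2}\|g\|_W.
\end{equation}
Since $\Mc(\psi_1+u)=u$, we have for $t\ge-T$,
\[(\Ec-\e_0\Mc_T)\Pc_Wg=g+(\Ec-\e_0)u_T+\e_0(\Mc-\Mc_T)(\psi_1+u).\]
By Lemma~\ref{lem:lin}, the second term on the right has norm $O(t_1^{-1/2}a^{-2}\|g\|_W)$. Let $y$ be the third term, restricted to $t\ge-T_0$. The pointwise bound in Lemma~\ref{lem:M}, and its separate bounds on $\Mc$ and $\Mc_T$, give
\[|t||A_y|\lesssim\|g\|_WW\min\{R^{-1},\langle vt\rangle^{-\frac34}\}\le R^{-\frac13}\|g\|_WW\Omega.\]
Together with~\eqref{eq:linN}, this shows that for $\rho\in\Bc$,
\begin{equation}\label{eq:contr}
\|D\Fc(\rho)\Pc_Wg-g\|_W\le C\big(\beta+a^2+R^{-\frac13}+a^{-2}(t_1^{-\frac14}+b)\big)\|g\|_W\le\tfrac12\|g\|_W.
\end{equation}

\step3 Existence of $\lambda_0$. By~\eqref{eq:match},
\[\Ec\rho_*-\Nc[\rho_*]=(\Ec-\e_0)\rho_*-\sum_p\big(\Nc_{f_p}[\alpha_p\rho_*]-f_p'(0)\Gamma(\alpha_pa)\alpha_p\rho_*\big).\]
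For $t\ge-T_0$ we have $(|t|/T)^{1/8}\le R^{-1/16}W_0$ and $|t|^{-1/4}\le t_1^{-1/4}W_0$. So Lemmas~\ref{lem:lin}, \ref{lem:exact} and~\ref{lem:noise} yield
\[\|\Fc(\rho_*)\|_{W_0}\lesssim at_1^{-\frac12}+a^3\big(R^{-\frac1{16}}+t_1^{-\frac14}\big)+b.\]
We choose $R,t_1,b$ so that this is a small enough multiple of $\beta a^3$. By~\eqref{eq:P} and~\eqref{eq:contr}, the map
\[g\mapsto g-\Fc(\rho_*+\Pc_{W_0}g)\]
is then a contraction of $\{\|g\|_{W_0}\le2\|\Fc(\rho_*)\|_{W_0}\}$, and $\|\Pc_{W_0}g\|_{W_0}\le\frac12\beta a$ on this ball.

This map is also Lipschitz from $\|\cdot\|_{W_0}$ to $L^\infty$, with a constant depending on $T$. Indeed $\Ec\Pc_{W_0}g-g=\Ec u_T$, and $\Nc,\Sc$ have this property by Lemmas~\ref{lem:traj} and~\ref{lem:Psi}. So the iterates converge uniformly to a bounded fixed point. We obtain a field $\rho_0$ with $\Fc(\rho_0)=0$ and $\|\rho_0-\rho_*\|_{W_0}\le\frac12\beta a$. For $t<-T_0$ we have $\rho_0-\rho_*=u_T$, and this restriction is an element $\lambda_0\in\Uc_T$ with $|\lambda_0|\lesssim a$.

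\step4 Nearby values of $\lambda$. Let $\lambda':=\lambda-\lambda_0$. By~\eqref{eq:lambda}, $\|\lambda'\|_{W_+}\lesssim_\kappa|\lambda'|$. Also $\|\cdot\|_{W_0}\le T^{z_0+1}\|\cdot\|_{W_+}$, and $D\Fc$ is bounded on $\Bc$ for $\|\cdot\|_{W_+}$. Hence $\rho_0+\lambda'\in\Bc$ and
\[\|\Fc(\rho_0+\lambda')\|_{W_+}\lesssim_\kappa T^{-z_0-2}.\]
We repeat the contraction for $g\mapsto g-\Fc(\rho_0+\lambda'+\Pc_{W_+}g)$ in the norm $\|\cdot\|_{W_+}$. All fields involved are within $O_\kappa(T^{-1})$ of $\rho_0$ in $\|\cdot\|_{W_0}$, so they lie in $\Bc$ and~\eqref{eq:contr} applies. As $\Pc_{W_+}g$ vanishes for $t<-T_0$, the resulting solution has the required past.
\end{proof}

\subsection{Macroscopic effect}
\begin{lem}\label{lem:macro}
There is $c_0\simeq a^2t_1^{-3}$ such that, for $b$-regular labels and $\rho\in\Bc$, the trajectories in the field $\alpha_1\rho$ satisfy
\[\int f_1(\dot x(-t_1))\,d\mu_1\le\int f_1^2-c_0.\]
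\end{lem}

\begin{proof}
We work at $t=-t_1$. Since the flow preserves Lebesgue measure,
\[\int\!\fint f_1(v)f_1(\dot x)\,dx_0dv=\int f_1^2-\frac12\int\!\fint\big(f_1(\dot x)-f_1(v)\big)^2dx_0dv.\]
We have $t_1|A_{\rho_*}(v,-t_1)|=a\big|\int_1^{T/t_1}q^{-2+i\sigma}e^{-ivt_1q}dq\big|$. This is $\gtrsim a$ for $|v|t_1\le c$, with $c$ a small constant. As $\beta$ is small, the same holds for $\rho$.

On the layer $\frac c2\le|v|t_1\le c$, Lemma~\ref{lem:traj} applies with $\Omega_1=\Omega$ and $L\lesssim1$. It gives $\xi=x_0+O(a)$ and
\[t_1(\dot x-v)=\alpha_1\Im(t_1A_\rho e^{ix_0})+O(a^2).\]
Moreover $|f_1'|\gtrsim1$ near $0$, by (H3). So this layer contributes $\gtrsim a^2t_1^{-3}$ to the last integral above. By Lemma~\ref{lem:noise}, passing from $f_1$ to $\mu_1$ costs at most $T^{-1/2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main} and Corollary~\ref{cor:main}}
Assume $N\ge C_\kappa T^3\log^5T$. By Lemma~\ref{lem:noise}, independent labels then fail to be $b$-regular with probability at most
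\begin{equation}\label{eq:fail}
\exp\Big(-\frac N{C_\kappa T^3\log^4T}\Big)\le\frac12.
\end{equation}

\step1 Entropy cost. Let $\Phi_\lambda$ map a configuration of labels to the configuration at time $-T_0$, when species $p$ moves in the field $\alpha_p(\rho_*+\lambda)$. Let $\Pm_\lambda$ be the image of $\Pm$ under $\Phi_\lambda$. It is a product measure. We claim that for $|\lambda|\le2$,
\begin{equation}\label{eq:chi}
\int\Big(\frac{d\Pm_\lambda}{d\Pm}\Big)^2d\Pm\le e^{C_\kappa N/T^3}.
\end{equation}
By~\eqref{eq:lambda}, \eqref{eq:w} and Gr\"onwall's lemma on $[-T,-T_0]$, we have $|\dot x-v|\lesssim_\kappa T^{-1}\langle vT\rangle^{-1}$. Hence (H1) gives $|\log f_p(\dot x)-\log f_p(v)|\lesssim_\kappa\langle v\rangle T^{-1}\langle vT\rangle^{-1}\le1$. By preservation of Lebesgue measure, each particle contributes to~\eqref{eq:chi} the factor
\begin{align*}
\int\!\fint\frac{f_p(v)^2}{f_p(\dot x)}&=1+\int\!\fint\frac{(f_p(v)-f_p(\dot x))^2}{f_p(\dot x)}\\
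&\le1+\frac{C_\kappa}{T^2}\int\frac{\langle v\rangle^2f_p}{\langle vT\rangle^2}\,dv\le1+\frac{C_\kappa}{T^3}.
\end{align*}

\step2 Lower bound. Let $E:=E_{T_0-t_1}$, viewed as a set of initial configurations. Fix a $b$-regular configuration of labels $X$. For $\lambda$ as in Proposition~\ref{prop:solve}, the particles moving in the field $\rho$ solve~\eqref{eq:Newton} on $[-T_0,-t_1]$, with initial data $\Phi_\lambda X$. By Lemma~\ref{lem:macro}, $\Phi_\lambda X\in E$. This holds for all $\lambda$ in a ball of radius $T^{-z_0-2}$ contained in $\{|\lambda|\le2\}$.

By~\eqref{eq:fail} and Fubini's theorem, the average of $\Pm_\lambda(E)$ over $\{|\lambda|\le2\}$ is therefore at least $T^{-C}$. Choose $\lambda$ with $\Pm_\lambda(E)\ge T^{-C}$. The Cauchy--Schwarz inequality and~\eqref{eq:chi} give
\[\Pm(E)\ge T^{-2C}e^{-C_\kappa N/T^3}\ge e^{-C_\kappa'N/T^3}.\]
Every large time has the form $T_0-t_1=T/R-t_1\simeq_\kappa T$. The lower bound follows.

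\step3 Upper bound. Keep the same $c_0$, but now apply Section~\ref{sec:field} on the interval $[-T,-T/2]$, with $W=1$. For $b$-regular labels, consider the map $\rho\mapsto\Ec^{-1}(\Nc[\rho]+\Sc[\rho])$ on $\{\|\rho\|_1\le\beta a\}$. By Lemmas~\ref{lem:lin}, \ref{lem:sum} and~\ref{lem:noise}, it has Lipschitz constant $O(\beta^2+b/a^2)$ and sends $0$ to a field of norm $O(b/a^2)$. It is thus a contraction of this ball, and its iterates converge uniformly as before.

The fixed point is the field of the solution of~\eqref{eq:Newton}. By Lemma~\ref{lem:traj}, no velocity changes by more than $C/T$. With Lemma~\ref{lem:noise}, the observable stays within $O(T^{-1/2})$ of $\int f_1^2$. So $E_{T/2}$ does not occur, and~\eqref{eq:fail} gives the upper bound.

\step4 Proof of the corollary. Take $T_N=(N/(C_0\log^5N))^{1/3}$. The bound in~(i) is Theorem~\ref{th:main}. Since $T_N/N\to0$, on $E_{T_N}$ the empirical distribution is at a fixed weak distance from any given continuous path starting at $f_1$, at the kinetic time $T_N/N$. This proves~(i).

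For~(ii), take $\Pm_N:=\Pm(\,\cdot\,|E_{T_N})$. The event $E_{T_N}$ is invariant under translations and under permutations within each species. The relative entropy of $\Pm_N$ with respect to $\Pm$ is at most $C_\kappa\log^5N$. Superadditivity of entropy with respect to a product measure gives the bound on marginals, and Pinsker's inequality gives $f_{N,1}^0\to f_1$. Averaging the inequality that defines $E_{T_N}$ gives the bound at time $T_N$, which excludes locally uniform convergence to a continuous path.\qed

\begin{thebibliography}{99}
\bibitem{Balescu} R.~Balescu. Irreversible processes in ionized gases. \emph{Phys. Fluids} 3, 1960.
\bibitem{BK} N.~J. Balmforth and R.~R. Kerswell. Saturation of electrostatic instability in two-species plasma. \emph{J. Plasma Phys.} 68, 2002.
\bibitem{Bed} J.~Bedrossian. Nonlinear echoes and Landau damping with insufficient regularity. \emph{Tunis. J. Math.} 3, 2021.
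\bibitem{BBP} H.~L. Berk, B.~N. Breizman, and M.~Pekker. Nonlinear dynamics of a driven mode near marginal stability. \emph{Phys. Rev. Lett.} 76, 1996.
\bibitem{BTD} R.~H. Berman, D.~J. Tetreault, and T.~H. Dupree. Simulation of phase space hole growth and the development of intermittent plasma turbulence. \emph{Phys. Fluids} 28, 1985.
\bibitem{BGSS} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond, and S.~Simonella. Statistical dynamics of a hard sphere gas: fluctuating Boltzmann equation and large deviations. \emph{Ann. of Math.} 198, 2023.
\bibitem{BLB} T.~Bodineau and P.~Le Bris. Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas. arXiv:2602.16440.
\bibitem{CR} E.~Caglioti and F.~Rousset. Quasi-stationary states for particle systems in the mean-field limit. \emph{J. Stat. Phys.} 129, 2007.
\bibitem{CJ} J.~D. Crawford and A.~Jayaraman. Nonlinear saturation of an electrostatic wave: mobile ions modify trapping scaling. \emph{Phys. Rev. Lett.} 77, 1996.
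\bibitem{D} M.~Duerinckx. On the size of chaos via Glauber calculus in the classical mean-field dynamics. \emph{Comm. Math. Phys.} 382, 2021.
\bibitem{DLB} M.~Duerinckx and C.~Le Bihan. Lenard--Balescu thermalization: rigorous derivation from a toy model. arXiv:2511.10778.
\bibitem{DSR} M.~Duerinckx and L.~Saint-Raymond. Lenard--Balescu correction to mean-field theory. \emph{Probab. Math. Phys.} 2, 2021. arXiv:1911.10151.
\bibitem{DW} M.~Duerinckx and R.~Winter. Well-posedness of the Lenard--Balescu equation with smooth interactions. \emph{Arch. Ration. Mech. Anal.} 247, 2023.
\bibitem{Dupree} T.~H. Dupree. Growth of phase-space density holes. \emph{Phys. Fluids} 26, 1983.
\bibitem{FR} E.~Faou and F.~Rousset. Landau damping in Sobolev spaces for the Vlasov-HMF model. \emph{Arch. Ration. Mech. Anal.} 219, 2016.
\bibitem{FB} O.~Feliachi and F.~Bouchet. Dynamical large deviations for homogeneous systems with long range interactions and the Balescu--Guernsey--Lenard equation. \emph{J. Stat. Phys.} 186, 2022.
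\bibitem{HN} D.~Han-Kwan and T.~T. Nguyen. Instabilities in the mean field limit. \emph{J. Stat. Phys.} 162, 2016.
\bibitem{Hickernell} F.~J. Hickernell. Time-dependent critical layers in shear flows on the beta-plane. \emph{J. Fluid Mech.} 142, 1984.
\bibitem{Lenard} A.~Lenard. On Bogoliubov's kinetic equation for a spatially homogeneous plasma. \emph{Ann. Physics} 10, 1960.
\bibitem{LD} M.~Lesur and P.~H. Diamond. Nonlinear instabilities driven by coherent phase-space structures. \emph{Phys. Rev. E} 87, 2013.
\bibitem{LZ} Z.~Lin and C.~Zeng. Small BGK waves and nonlinear Landau damping. \emph{Comm. Math. Phys.} 306, 2011.
\bibitem{MV} C.~Mouhot and C.~Villani. On Landau damping. \emph{Acta Math.} 207, 2011.
\bibitem{Penrose} O.~Penrose. Electrostatic instabilities of a uniform non-Maxwellian plasma. \emph{Phys. Fluids} 3, 1960.
\end{thebibliography}
\end{document}
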